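\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bm}{\mathfrak{m}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\oY}{\overline{Y}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
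\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Finite generation of adjoint rings in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that adjoint rings of strongly $F$-regular pairs are finitely generated, in every dimension and every characteristic $p>0$. In particular, every smooth projective variety of general type has a finitely generated canonical ring and a minimal model. For Kawamata log terminal pairs that admit a log resolution, we also obtain the existence of flips and the base point free theorem. The main tool is a numerical version of uniformly $F$-compatible ideals.
\end{abstract}
\maketitle

\section{Introduction}

In this paper, we prove finite generation of adjoint rings in positive characteristic. Over the complex numbers this is a theorem of Birkar, Cascini, Hacon and M\textsuperscript{c}Kernan \cite{BCHM}; see also \cite{SiuFG} and \cite{CL}. The algebraic proofs create a center of log canonicity on a resolution, find sections on that center, and lift them by Kawamata--Viehweg vanishing. In characteristic $p$, resolution of singularities is open and the vanishing theorem is false.

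Schwede introduced \emph{centers of $F$-purity} as a substitute for centers of log canonicity, and identified them with the prime \emph{uniformly $F$-compatible} ideals \cite{Sch}. Lifting sections from such centers with the Frobenius trace \cite{SchLin} led to the base point free results of \cite{CTX} and to the minimal model program for threefolds in characteristic at least five \cite{HX, Bir, BW, HW5}. For fourfolds there are partial results, see \cite{HW4, Wal}. A basic obstacle to going further is that only sections in the image of the trace can be lifted, and a center may have none.

Our main result is the following. Positivity is relative to the base.
\vskip 6pt\noindent
{\bf Theorem \ref{ThmMain}. }{\it Let $X$ be a normal variety, projective over an affine variety over a perfect field of characteristic $p>0$. Suppose that $(X,\Delta)$ is strongly $F$-regular, or that it is Kawamata log terminal and has a log resolution. Let $M$ be nef and big, let $N_1,\dots,N_r$ be nef, and set $D_i=K_X+\Delta+M+N_i$. Then
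\[
\bigoplus_{m_1,\dots,m_r\ge0}H^0\big(X,\lfloor m_1D_1+\dots+m_rD_r\rfloor\big)
\]
is finitely generated.}
\vskip 6pt\noindent
For these pairs it follows that flips exist and that the base point free theorem holds, see Corollary \ref{CorMMP}. Smooth varieties are strongly $F$-regular, so the next statement is unconditional.
\vskip 6pt\noindent
{\bf Corollary \ref{CorMinimal}. }{\it A smooth projective variety of general type over an algebraically closed field of characteristic $p>0$ has a finitely generated canonical ring and a $\bQ$-factorial terminal minimal model.}
\vskip 6pt\noindent
To our knowledge, in dimension at least four neither assertion was known for any $p$.

We do not lift sections from centers. Instead we replace compatible ideals of the section ring by real valued filtrations, which we call \emph{gauges}. A gauge which is large enough in one degree must grow linearly (Proposition \ref{PropAmplify}). We apply this fact in three ways. Applied to jets at the generic point, it gives a formula for all asymptotic orders of vanishing in terms of finitely many determinants. Hence there is a rational Zariski decomposition on a birational model (Theorem \ref{ThmZariski}). Applied to jets at one closed point, it bounds Seshadri constants of the positive part. Applied to jets at two points, it bounds chains of curves on which the positive part is trivial. These two bounds imply that the positive part is semiample.

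Several ideas come from earlier work. Proposition \ref{PropAmplify} is modeled on Siu's iteration for the invariance of plurigenera \cite{Siu}, with the stable sections of \cite{SchLin} in place of an extension theorem. Lemma \ref{LemNormalize} is a form of the uniform bounds of Hochster and Huneke \cite{HH}; compare \cite{Mus}. The use of Seshadri constants and nef reduction follows \cite{CTX}. Semiampleness is finally obtained from theorems of Keel, Cascini--Tanaka and Koll\'ar. The passage to several divisors is the projective bundle argument of \cite{BCHM}, and minimal models are extracted from finite generation as in \cite{HK, CoL}.

\section{Definitions and notations}

Throughout, $k$ is a perfect field of characteristic $p>0$, and $X$ is a normal variety of dimension $d\geq1$, projective over an affine $k$-variety $U=\Spec\Lambda$. We may take $\Lambda=H^0(X,\cO_X)$. The words ample, nef, big and semiample refer to $\bQ$-Cartier $\bQ$-divisors and are meant over $U$. \emph{Complete} means proper over $k$.

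We view $H^0(X,G)$ as a subset of $K=k(X)$. A \emph{valuation} is a divisorial valuation of $K$ with a center on $X$, unless we say otherwise. The value of a valuation on a set is the infimum of its values. The ring in Theorem \ref{ThmMain} is denoted $R(X;D_1,\dots,D_r)$. Its finite generation is unaffected if each $D_i$ is replaced by a divisor $\bQ$-linearly equivalent to a positive multiple.

\subsection{Strongly $F$-regular pairs}
A \emph{pair} $(X,\Delta)$ has $\Delta$ an effective $\bQ$-divisor and $K_X+\Delta$ $\bQ$-Cartier. Log resolutions are projective.

\begin{definition}\cite{HaWa}
A pair is \emph{strongly $F$-regular} if, on every affine open set and for every nonzero function $c$, the map $\cO_X\to F^e_*\cO_X(\lceil(p^e-1)\Delta\rceil)$ sending $1$ to $c$ splits for some $e>0$.
\end{definition}

This property is preserved by extending $k$, and by adding a sufficiently small multiple of an effective $\bQ$-Cartier divisor to $\Delta$. It holds for simple normal crossing pairs with coefficients less than one. If $q=p^e$ and $(q-1)(K_X+\Delta)$ is Cartier, it implies that the trace
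\begin{equation}\label{EqTrace}
\Tr: F^e_*\cO_X\big((1-q)(K_X+\Delta)-E\big)\to\cO_X
\end{equation}
is surjective for $E=0$. For any fixed effective Cartier divisor $E$, the same holds once $q$ is large.

\subsection{Results that we quote}\label{SubQuote}
Here $k$ is algebraically closed and uncountable.
\begin{itemize}
\item[(A)] \cite[Theorem 1.5]{Keeler} Given a coherent sheaf $\mathcal F$ and an ample Cartier divisor $H$ on $X$, there is $j_0$ with $H^i(X,\mathcal F(jH+N))=0$ for all $i>0$, $j\geq j_0$ and nef Cartier $N$.
\item[(B)] \cite[Theorem 0.2, Lemma 1.4]{Keel} A nef line bundle on a projective $k$-scheme is semiample if it is semiample on its exceptional locus. For a nef and big line bundle on a variety, this locus is a proper closed subset. Semiampleness descends along finite universal homeomorphisms, and hence along proper surjections with geometrically connected fibers.
\item[(C)] \cite[Theorem 1.1]{CT} For a projective morphism of noetherian $\mathbb F_p$-schemes, a line bundle which is semiample on every fiber is relatively semiample. For schemes of finite type over $k$, closed fibers suffice. Indeed, the data descend to a countable subfield, and every fiber of the descended morphism becomes a closed fiber over $k$ after a field extension.
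\item[(D)] \cite[Theorem 6]{Kol} A finite set theoretic equivalence relation on an affine $k$-scheme $Z$ of finite type has a geometric quotient. The quotient is affine and $Z$ is finite over it.
\item[(E)] \cite[Theorem 2.1]{BCE}, \cite[Section 2]{CTX} For a nef divisor $P$ on a normal projective variety $V$, there is an almost holomorphic dominant map $V\dashrightarrow Z$, the \emph{nef reduction}, with the following properties. The divisor $P$ is numerically trivial on a very general fiber, and every $P$-trivial curve through a very general point lies in a fiber.
\item[(F)] \cite{Rees} At a closed point $w$ of a normal variety, any two divisorial valuations centered at $w$, and the $\bm_w$-adic order, are bounded by constant multiples of each other.
\end{itemize}

\section{Uniformly $F$-compatible gauges}\label{SecGauges}

In Sections \ref{SecGauges}--\ref{SecSemiample} we assume that $k$ is algebraically closed and uncountable, that $(X,\Delta)$ is strongly $F$-regular, and that $D$ is a big divisor such that $\theta D-(K_X+\Delta)$ is ample for some rational $\theta>0$. Our goal is to show that $R(X;D)$ is finitely generated.

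When $D$ is Cartier, we write
\[
S=\bigoplus_{m\ge0}S_m\subseteq K[t],\qquad S_m=H^0(X,mD)\,t^m .
\]
For a valuation $v$, set $\sigma_v=\lim v(H^0(X,mD))/m=\inf v(H^0(X,mD))/m$. For $st^m\in S_m$ set $|st^m|_v=v(s)-m\sigma_v\geq0$.

\begin{lemma}\label{LemNormalize}
After enlarging $\Delta$ and replacing $D$ by a divisor linearly equivalent to a positive integer multiple, we may assume the following.
\begin{itemize}
\item[(a)] $D$ is Cartier, and $0\le H\le D$ for a very ample Cartier divisor $H$. In particular $t\in S_1$, and $S$ has fraction field $K(t)$.
\item[(b)] $|S_m|_v\le|t|_v$ for every $m\geq0$ and every valuation $v$.
\item[(c)] There are $\theta,\epsilon>0$ with $\theta+2\epsilon<1$ such that $(X,\Delta+\epsilon D)$ is strongly $F$-regular. There is a power $q_0>1$ of $p$ such that $(q_0-1)\theta$ and $(q_0-1)\epsilon$ are integers, and $(q_0-1)(\theta D-K_X-\Delta)$ is Cartier and base point free.
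\end{itemize}
\end{lemma}
\begin{proof}
Fix a very ample $H$. Since $D$ is big, we may assume that $D$ is Cartier, $D\geq H$ and $\theta<1$. Let $R=\bigoplus_{j\geq0}H^0(X,jH)$, and let $A\subseteq R$ be a generically separable Noether normalization. By \cite[Lemmas 6.4 and 6.5]{HH}, there is a nonzero $c\in R$ with $cR^{1/q}\subseteq R[A^{1/q}]\cong R\otimes_AA^{1/q}$ for all $q=p^e$. The last module is free over $R$. Taking coordinates gives an identity
\[
c^qx=\sum_i\psi_i(x)^q\,a_i\qquad(x\in\operatorname{Frac}R),
\]
where $a_i\in R$ and the $\psi_i$ are $p^{-e}$-linear maps preserving $R$. These maps localize to the $\mathbb G_m$-bundle $\Spec R\setminus V(R_+)$ over $X$. They therefore carry $H^0(X,qmD)$ into $\bigoplus_{j\in\bZ}H^0(X,mD+jH)$.

We may assume that $c$ has a nonzero homogeneous component $c_0$ of degree $j_0>0$. For $x\in H^0(X,qmD)$, compare terms of degree $qj_0$. We find that $c_0^qx$ is a sum of products $y^qa$ with $y\in H^0(X,mD+jH)$, $a\in H^0(X,q(j_0-j)H)$ and $j\le j_0$. As $H$ is base point free, $qv(c_0)+v(x)\geq qv(H^0(X,mD+j_0H))$. Letting $q\to\infty$ gives
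\[
v\big(H^0(X,(m+j_0)D)\big)\le v(c_0)+m\sigma_v .
\]
Replacing $D$ and $H$ by $j_0D+\Div c_0$ and $j_0H+\Div c_0$ yields (a) and (b).

For (c), choose a Cartier divisor $H_0$ with $K_X+H_0\geq0$, and add $(K_X+\Delta+H_0)/(p^e-1)$ to $\Delta$ for some large $e$. This makes the index of $K_X+\Delta$ prime to $p$. Ampleness is an open condition, so $\theta$ can be chosen with denominator prime to $p$. Now take $\epsilon$ small with denominator prime to $p$, and then choose $q_0$.
\end{proof}

From now on $q=p^e$ denotes a power of $q_0$, and $\theta'=\theta+\epsilon$. Put
\[
\cC_q=\Hom\big(F^e_*\cO_X(-(q-1)\theta D),\cO_X\big).
\]
We regard $\phi\in\cC_q$ as a $p^{-e}$-linear map of $K$, and extend it to a $p^{-e}$-linear map of $K(t)$ by
\[
\phi(st^j)=\begin{cases}\phi(s)t^m&\text{if }j=qm-(q-1)\theta\text{ with }m\in\bZ,\\0&\text{otherwise.}\end{cases}
\]
Then $\phi(S)\subseteq S$, and $\cC_q\circ\cC_{q'}\subseteq\cC_{qq'}$.

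\begin{lemma}\label{LemReproduce}
There is an integer $\ell\geq1$ with the following properties. Set
\[
V=H^0(X,\ell H)\,t^\ell,\qquad W_q=H^0\big(X,q\ell H-(q-1)\theta'D\big)\,t^{q\ell-(q-1)\theta'},
\]
which are subsets of $S$.
\begin{itemize}
\item[(a)] $V\subseteq\sum_{\phi\in\cC_q}\phi\big(t^{(q-1)\epsilon}W_q\big)$ for every $q$.
\item[(b)] For every nonzero homogeneous $c\in S$, we have $V\subseteq\sum_{\phi\in\cC_q}\phi(cS)$ for arbitrarily large $q$.
\end{itemize}
\end{lemma}
\begin{proof}
Apply \eqref{EqTrace} to $(X,\Delta+\epsilon D)$, and precompose with generating sections of $(q_0-1)(\theta D-K_X-\Delta)$. We obtain finitely many elements of $\cC_{q_0}$ which define a surjection
\[
\bigoplus F^{e_0}_*\cO_X(-(q_0-1)\theta'D)\to\cO_X,\qquad q_0=p^{e_0}.
\]
Take $\ell$ so large that $\ell H-\theta'D$ is ample and that (A) holds for the kernel with $j_0=\ell$. Set $G_q=\ell H+(q-1)(\ell H-\theta'D)$. Twisting by $G_q$ gives $H^0(G_q)\subseteq\sum_{\phi\in\cC_{q_0}}\phi(H^0(G_{qq_0}))$. Starting with $G_1=\ell H$ and iterating proves (a).

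For (b), write $c=c_0t^l$, and use \eqref{EqTrace} with $E=lD+\Div c_0$ and some large $q'$. The same construction and Serre vanishing give $H^0(G_q)\subseteq\sum_{\phi\in\cC_{q'}}\phi(c_0H^0(G_{qq'}-lD))$ for $q\gg0$. Combine this with (a).
\end{proof}

We fix $\ell$ and set $u=t^\ell\in V$.

\begin{definition}
A \emph{gauge of defect $a\geq0$} is a function $g$ from the homogeneous elements of $S$ to $[0,\infty]$, with $g(0)=\infty$, such that
\[
g(x+y)\geq\min\{g(x),g(y)\},\qquad g(xy)\geq g(x)+g(y),\qquad g(\phi(x))\geq g(x)/q-a
\]
for all $q$ and all $\phi\in\cC_q$. In the first inequality $x$ and $y$ have the same degree. The value of $g$ on a set is the infimum of its values.
\end{definition}

Gauges with values in $\{0,\infty\}$ correspond to homogeneous ideals stable under all $\cC_q$, which are the analogues of the uniformly $F$-compatible ideals of \cite{Sch}. Set $T(a)=\lceil(\ell+2)(a+1)/\epsilon\rceil$.

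\begin{proposition}\label{PropAmplify}
Let $g$ be a gauge of defect $a$. If $g(uS_m)\geq T(a)$ for some $m\geq1$, then $g(uS_n)\geq n/m$ for all $n\geq m$.
\end{proposition}
\begin{proof}
Write $T=T(a)$, fix a nonzero $z\in S_n$, and put $h=g(zV)$. It suffices to prove $h\geq n/m$, so assume that $h$ is finite. Let $\nu=\lfloor n/m\rfloor\geq n/2m$, and consider
\[
x=t^{(\ell+2)\nu}z,\qquad Q=(uS_m)^\nu\,S_{n-\nu m+2\nu}.
\]
They have the same degree. By Lemma \ref{LemNormalize}(b), every valuation satisfies
\[
|Q|_v\le\big((\ell+1)\nu+1\big)|t|_v\le|x|_v .
\]
So $x$ is integral over the finite $\Lambda$-module $Q$. Hence there is $j_1$ with $x^j\in Q^{j-j_1}S$ for all $j\geq j_1$, and
\begin{equation}\label{EqGain}
g(x^j)\geq(j-j_1)\nu T .
\end{equation}

For large $q$ set
\[
i=\Big\lceil\frac{(q-1)\theta'}{n}\Big\rceil,\qquad j=\Big\lfloor\frac{(q-1)\epsilon}{(\ell+2)\nu}\Big\rfloor,\qquad r=in-(q-1)\theta'\in[0,n).
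\]
Then $z^iW_q\subseteq H^0(X,q\ell H+rD)\,t^{q\ell+r}$. For each of the finitely many $r$, the direct sum of the spaces $H^0(X,b\ell H+rD)$, $b\geq0$, is a finite module over $\Lambda[V]$. Thus $z^iW_q\subseteq V^{q-j_2}S$, with $j_2$ independent of $q$. Note that
\[
\lim_{q\to\infty}\frac{i+j}{q}=\frac{\theta'}{n}+\frac{\epsilon}{(\ell+2)\nu}\le\frac{(\theta'+\epsilon)m}{n}<\frac mn\le 1 .
\]
In particular $j_2\le i+j\le q$ for large $q$, and therefore
\[
z^q\,t^{(q-1)\epsilon}\,W_q\subseteq(zV)^{q-i-j}\,x^j\,S .
\]
By Lemma \ref{LemReproduce}(a), every element of $zV$ is a sum of images of elements of the left side under maps in $\cC_q$. With \eqref{EqGain} this gives
\[
h\geq\frac{(q-i-j)h+(j-j_1)\nu T}{q}-a .
\]
Letting $q\to\infty$, we obtain $hm/n\geq\epsilon T/(\ell+2)-a\geq1$.
\end{proof}

Most of our gauges arise as follows. Let $\cO$ be a perfect $k$-algebra, and let $\phi\in\cC_q$ act on $\cO\otimes_kS$ by $b\otimes x\mapsto b^{1/q}\otimes\phi(x)$. A \emph{filtration of defect $a$} is a function $F:\cO\otimes_k S\to\bZ_{\geq0}\cup\{\infty\}$, with $F(0)=\infty$, satisfying the three inequalities above for all elements, homogeneous or not. Write $\deg$ for the top degree in $t$. For $x\in S_n$ define
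\[
g_F(x)=\sup\Big\{\min_i\big(F(x_i)+n-\deg x_i\big)\ \Big|\ x=\sum_ix_i,\ \ x_i\in\cO\otimes S_{\le n}\Big\},
\]
where the sums are finite.

\begin{lemma}\label{LemPigeon}
The function $g_F$ is a gauge of defect $a$. If $(\cO\otimes S)/\{F\geq T\}$ has length at most $N$ over $\cO$, then $g_F(S_m)\geq T$ for some $m$ with $T\le m\le(N+1)T$.
\end{lemma}
\begin{proof}
Decompositions can be added, multiplied, and mapped by $\phi$. If $\phi$ takes degree $n$ to degree $n'$, then $n'-\deg\phi(x_i)\geq(n-\deg x_i)/q$. This proves the first claim.

The images of $\cO\otimes S_{\le jT}$ in the quotient increase with $j$. So they agree for $j$ and $j+1$ for some $0\le j\le N$. Put $m=(j+1)T$. Every $x\in S_m$ is then $x'+(x-x')$ with $\deg x'\le m-T$ and $F(x-x')\geq T$.
\end{proof}

\section{Jets and the Zariski decomposition}\label{SecJets}

In this section we show that $v\mapsto\sigma_v$ is given by a $\bQ$-Cartier divisor on a birational model. We work with the homogeneous ideal
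\[
\tau=uS+\sum_q\sum_{\phi\in\cC_q}\phi(uS).
\]
By Lemma \ref{LemReproduce}(b), it is the smallest nonzero homogeneous ideal stable under all $\cC_q$; compare \cite[Theorem 6.3]{Sch}. The same lemma, with $c=u^2$, shows that for every $q_1$
\begin{equation}\label{EqTau}
\tau\subseteq\sum_{q\geq q_1}\sum_{\phi\in\cC_q}\phi(u^2S).
\end{equation}

Let $\Omega$ be an algebraic closure of $K(t)$. Let $I$ be the kernel of the multiplication map $\Omega\otimes_kK(t)\to\Omega$, and let $\ord$ be the $I$-adic order. The local ring at $I$ is regular of dimension $d+1$, so $I^{qj+(d+1)(q-1)}\subseteq(I^j)^{[q]}$. Consequently
\[
\ord\phi(x)\geq\ord(x)/q-a,\qquad a=d+2,
\]
for every $\phi\in\cC_q$. In this section we fix this $a$ and set $T=T(a)$.

Let $\cJ=(\Omega\otimes_kK(t))/I^T$, of dimension $N$ over $\Omega$. The \emph{jet} $J(x)$ of $x\in K(t)$ is the class of $1\otimes x$. We record three elementary facts.
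\begin{itemize}
\item[(i)] $J(\tau)$ spans $\cJ$. Indeed, the span of $J(S)$ is an Artinian subalgebra and so contains $J(K(t))$, and $J(u)$ is a unit.
\item[(ii)] Put $y=t^{-1}\otimes t-1$. Then $J(st^m)=t^m\cdot(1\otimes s)(1+y)^m$. So $J(\tau_m)\subseteq t^m\cJ_K$, where the image $\cJ_K$ of $(K\otimes_kK)[y]$ is a $K$-form of $\cJ$.
\item[(iii)] For each $m$, the span of $J(\tau_m)$ over $\Lambda\subseteq\Omega$ is spanned by the jets of finitely many elements of $\tau_m$. This holds because the image of $\Lambda\otimes_k\Lambda$ in $\cJ$ is finite over $\Lambda\otimes1$.
\end{itemize}

Fix a valuation $v$ and $\lambda\in\bR$. Extend $v$ to the real valuation $w(\sum s_mt^m)=\min(v(s_m)-m\lambda)$ of $K(t)$, and then to $\Omega$. Let $(\cO,\bm)$ be the resulting valuation ring. For homogeneous $x\in S_m$ we have
\begin{equation}\label{EqWeight}
w(x)=|x|_v+m(\sigma_v-\lambda).
\end{equation}
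Let $\cW_m$ be the $\cO$-span of $J(\tau_m)$. We write $\cW=\sum_m\cW_m$, and use $\cW_{\le n}$ and $\cW_{<n}$ for partial sums.

\begin{lemma}\label{LemBelow}
There is $n_0>\ell$, independent of $v$ and $\lambda$, such that $\cW=\cW_{<n_0}$ whenever $\lambda<\sigma_v$.
\end{lemma}
\begin{proof}
We first check that $\cW$ is finitely generated. Let $\cO_v\subseteq K$ be the valuation ring of $v$, with uniformizer $\pi$. The $\cO$-subalgebra $\cW^0\subseteq\cJ$ generated by $1\otimes\cO_v$ and $y$ is a finite $\cO$-module. For a power $q\geq T$ of $p$ we have $J(\pi^qx)=\pi^qJ(x)$. Hence $\cW_m\subseteq b_m\cW^0$ with $b_m\in\Omega$ and $w(b_m)\geq m(\sigma_v-\lambda)-qv(\pi)$. This tends to infinity, so the claim follows from (i) and (iii).

For $x\in\cO\otimes_k S$ define
\[
F(x)=\sup\{\ord(x-x')\mid x'\in\bm\otimes_k S\}.
\]
Since $\bm^{1/q}=\bm$, this is a filtration of defect $a$. The quotient by $\{F\geq T\}$ is $\cW'/\bm\cW'$, where $\cW'\subseteq\Omega^N$ is the $\cO$-span of $J(S)$. It has dimension at most $N$ over $\cO/\bm$. Set $m_0=(N+1)T$. By Lemma \ref{LemPigeon} and Proposition \ref{PropAmplify},
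\[
g_F(uS_j)\geq j/m_0\qquad\text{for all }j\geq m_0 .
\]

Choose $n_0>\ell$ with $(n_0-1)/m_0\geq T+a$, and let $n\geq n_0$. By \eqref{EqTau}, $\tau_n$ is spanned by elements $\phi(u^2z)$ with $\phi\in\cC_q$ and $z\in S_j$, where $j=qn-(q-1)\theta-2\ell$. Since $\theta<1$, we can take $q$ so large that $j\geq q(n-1)$. Write $uz=\sum x_i$ with $\deg x_i\le j+\ell$ and
\[
F(x_i)+j+\ell-\deg x_i\geq j/m_0 .
\]
Each $\phi(ux_i)$ lies in $\cO\otimes\tau$. If $\deg x_i<j+\ell$, it has degree less than $n$. Otherwise there is $x_i'\in\bm\otimes S$ with $\ord(x_i-x_i')\geq j/m_0$, and then
\[
\ord\phi\big(u(x_i-x_i')\big)\geq(n-1)/m_0-a\geq T .
\]
In this case $\phi(ux_i)$ has the same image in $\cJ$ as $\phi(ux_i')\in\bm\otimes\tau$. Thus $\cW_n\subseteq\cW_{<n}+\bm\cW$ for all $n\geq n_0$. Nakayama's lemma finishes the proof.
\end{proof}

\begin{lemma}\label{LemAbove}
If $\cW_{n_1}\subseteq\cW_{\le n_1-T}$ for some $n_1>\ell$, then $\lambda\le\sigma_v$.
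\end{lemma}
\begin{proof}
This time use the filtration $F=\ord$ on $\cO\otimes_k S$. Put $m=n_1-\ell$. Since $uS_m\subseteq\tau_{n_1}$, the hypothesis gives $g_F(uS_m)\geq T$. So $g_F(uS_n)\geq n/m$ for all $n\geq m$.

Take a decomposition of $uz$, for $z\in S_n$, which witnesses this inequality, and apply the multiplication map to $\Omega$. The terms with $F>0$ vanish, and the others have degree at most $n+\ell-n/m$. Thus $uz$ is an $\cO$-linear combination of elements of $S$ of at most that degree. If $\lambda>\sigma_v$, then \eqref{EqWeight} gives
\[
|uS_n|_v\geq(\lambda-\sigma_v)\,n/m .
\]
This is impossible for large $n$, since $|uS_n|_v\le(\ell+1)|t|_v$.
\end{proof}

\begin{theorem}\label{ThmZariski}
There are a projective birational morphism $Y\to X$ with $Y$ normal, an integer $b>0$, and a Cartier divisor $P$ on $Y$ such that $v(P)=-b\sigma_v$ for every valuation $v$. In particular $H^0(X,mbD)=H^0(Y,mP)$ for all $m\geq0$.
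\end{theorem}
\begin{proof}
Let $n_1=Nn_0+T$, and collect the finitely many elements given by (iii) in degrees at most $n_1$. For each set $\alpha$ of $N$ of these elements with independent jets, let $d_\alpha$ be the sum of their degrees. By (ii), the determinant of their jets in a fixed basis of $\cJ_K$ is $\delta_\alpha t^{d_\alpha}$ with $\delta_\alpha\in K^*$. These data do not depend on $v$ or $\lambda$. Call $\alpha$ \emph{low} if $d_\alpha\le Nn_0$, and \emph{high} otherwise.

By Cramer's rule, $\alpha$ gives an $\cO$-basis of $\cW_{\le n_1}$ exactly when it minimizes $v(\delta_\alpha)-\lambda d_\alpha$. If $\lambda<\sigma_v$, some low set gives a basis, by Lemma \ref{LemBelow}. Conversely, if a low set gives a basis, then $\cW_{n_1}\subseteq\cW_{\le n_1-T}$, and so $\lambda\le\sigma_v$ by Lemma \ref{LemAbove}. It follows that sets of both kinds exist, and that
\[
\sigma_v=\min_{\alpha\text{ high}}\ \max_{\beta\text{ low}}\ \frac{v(\delta_\alpha/\delta_\beta)}{d_\alpha-d_\beta}.
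\]
Clearing denominators, $b\sigma_v=\min_\alpha\max_\beta v(f_{\alpha\beta})$ for finitely many $f_{\alpha\beta}\in K^*$. Take a normalized blowup on which each fractional ideal $\mathfrak f_\alpha=\sum_\beta f_{\alpha\beta}^{-1}\cO_X$ becomes invertible. Then take a further one, $Y$, on which $\sum_\alpha\mathfrak f_\alpha^{-1}$ becomes invertible, say equal to $\cO_Y(P)$. This proves the first statement. The second follows from the inequalities $v(H^0(X,mD))\geq m\sigma_v\geq-mv(D)$.
\end{proof}

\section{Complete curves in the cone}\label{SecCurves}

We replace $D$ by $bD$ and apply Lemma \ref{LemNormalize} again. Then all the results of Section \ref{SecGauges} are available, and in addition $S_m=H^0(Y,mP)t^m$ and $v(P)=-\sigma_v$. In particular $P$ is big. Applying Lemma \ref{LemNormalize}(b) to a valuation centered at a given point, we obtain the following.
\begin{itemize}
\item[$(*)$] For every closed point $w\in Y$ there are $z_n\in S_n$ such that the $\bm_w$-adic order of $uz_n$, as a section of $(n+\ell)P$, is bounded independently of $n$.
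\end{itemize}

\begin{lemma}\label{LemCurve}
Let $\Sigma$ be a complete irreducible curve in a normal variety $W$. Let $w,w'\in\Sigma$ be closed points and let $j\geq1$.
\begin{itemize}
\item[(a)] There is a constant $C$ such that $L\cdot\Sigma\geq-C$ for every line bundle $L$ on $W$ with a global section of order less than $j$ at $w$.
\item[(b)] There is $j'$ such that every global function on $W$ of order at least $j'$ at $w'$ has order at least $j$ at $w$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\cI^{(i)}$ be the symbolic powers of the ideal of $\Sigma$. The completion of $\cO_{W,w}$ is a domain, so Chevalley's lemma gives $i$ with $\cI^{(i)}_w\subseteq\bm_w^j$.

In (a), the section induces a nonzero section of $(\cI^{(l)}/\cI^{(l+1)})\otimes L$ for some $l<i$. The sheaves $\cI^{(l)}/\cI^{(l+1)}$ are finitely many fixed torsion free sheaves on $\Sigma$, so the degree of $L$ is bounded below.

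In (b), the space $H^0(W,\cO_W/\cI^{(i)})$ has finite dimension and injects into the stalk at $w'$. It therefore injects into that stalk modulo $\bm_{w'}^{j'}$ for large $j'$.
\end{proof}

By $(*)$ and Lemma \ref{LemCurve}(a), $P$ is nef. Consider the line bundle
\[
\bL=\Spec_Y\bigoplus_{m\geq0}\cO_Y(mP)t^m,
\]
whose ring of functions is $S$. Let $Z_0$ be its zero section, and let $\oY=\bL\cup\Xi$ be the $\mathbb P^1$-bundle obtained by adding the section at infinity. Omitting pullbacks from the notation, we have $\Xi\sim Z_0+P$ and $\Xi|_\Xi\sim P$. So $\Xi$ is nef. Also $H^0(\oY,n\Xi)=S_{\le n}$, and restriction to $\Xi$ takes the coefficient of degree $n$.

If a complete irreducible curve $\Sigma\subseteq\bL$ is not contained in $Z_0$, then $0=\Xi\cdot\Sigma=Z_0\cdot\Sigma+P\cdot\Sigma$. Hence $\Sigma$ misses $Z_0$, and $P\cdot\Sigma=0$.

\begin{lemma}\label{LemOrders}
There is a constant $a$ with the following property. Every closed point $y\in\bL$ is the center of a divisorial valuation $o_y$ of $K(t)$ which is a filtration of defect $a$ on $S$.
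\end{lemma}
\begin{proof}
Every proper subvariety of $\bL$ is dominated by a prime divisor on its normalized blowup. By noetherian induction, $\bL$ is covered by the images of finitely many birational morphisms $\bL'\to\bL$ with $\bL'$ smooth. Let $o_y$ be the order at a closed point of some $\bL'$ above $y$.

Let $\omega$ be a rational top form defining $K_X$. Each $\phi\in\cC_q$ acts on $K(t)$ by
\[
x\mapsto\Tr_{\omega\wedge dt/t}\big(ft^{(q-1)\theta}x\big),\qquad f\in H^0\big(X,(q-1)(\theta D-K_X)\big).
\]
The poles of $f$ on $\bL'$ are bounded by $q-1$ times a fixed divisor. So there is an effective divisor $G$ on $\bL'$, independent of $q$ and $\phi$, with $\phi(\cO_{\bL'})\subseteq\cO_{\bL'}(G)$. As in Section \ref{SecJets}, we can take $a$ to be $d+2$ plus the largest multiplicity of these divisors $G$.
\end{proof}

\begin{proposition}\label{PropSeshadri}
For every closed point $y\in\bL$ there is $\eta>0$ such that $\Xi\cdot\Sigma\geq\eta\mult_y\Sigma$ for every complete irreducible curve $\Sigma\subseteq\oY$ which contains $y$ and meets $\Xi$.

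In particular, let $W\subseteq\oY$ be a complete subvariety through $y$. If $W\cap\bL$ contains no complete curve through $y$, then $\Xi^{\dim W}\cdot W>0$.
\end{proposition}
\begin{proof}
Use the filtration $F=o_y$, with $\cO=k$. By Lemma \ref{LemPigeon} and Proposition \ref{PropAmplify}, there is $m$ with $g_F(uS_n)\geq n/m$ for all $n\geq m$. Choose $w\in\Sigma\cap\Xi$, and take $z_n$ as in $(*)$. Add up the terms of top degree in a decomposition of $uz_n$ that witnesses the inequality. This gives $f_n\in S_{\le n+\ell}$ with top coefficient $uz_n$ and $o_y(f_n)\geq n/m$. As a section of $(n+\ell)\Xi$, it has bounded order at $w$.

Let $E$ be the exceptional Cartier divisor on the normalized blowup of $\bm_y$. By (F), there is $\eta>0$, independent of $\Sigma$, such that $f_n$ is a section of $(n+\ell)\Xi-\lfloor\eta n\rfloor E$. Apply Lemma \ref{LemCurve}(a) to the strict transform of $\Sigma$, divide by $n$, and let $n\to\infty$. This proves the inequality.

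In the last statement, $\Xi|_W$ has positive Seshadri constant at $y$. It therefore has positive top self-intersection \cite[Propositions 5.1.5 and 5.1.9]{Laz}.
\end{proof}

For a closed point $y\in\bL\setminus Z_0$, let $\Gamma_y$ be the union of $y$ and all connected complete curves in $\bL$ through $y$. It does not meet $Z_0$.

\begin{proposition}\label{PropBounded}
The set $\Gamma_y$ is closed and complete.
\end{proposition}
\begin{proof}
By (A) and Castelnuovo--Mumford regularity, there is a very ample divisor $H_Y$ on $Y$ such that $H_Y+mP$ is base point free and $H^i(Y,jH_Y+mP)=0$ for all $i,j>0$ and $m\geq0$. Thus $H^i(\bL,jH_Y)=0$ for $i,j>0$.

Put $r=d+2$. Since $P$ is big, we can fix nonzero sections $c_0$ of $(r+1)H_Y$ and $c_1$ of $lP-(r+1)H_Y$ for some $l$. Set $c=c_0c_1t^l\in S_l$. By Lemma \ref{LemReproduce}(b), $u\in\sum_{\phi\in\cC_q}\phi(cS)$ for some $q$. Fix an integer $T'\geq q(T(2a)+2a)$, with $a$ as in Lemma \ref{LemOrders}.

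Let $y'\in\Gamma_y\setminus\{y\}$. Consider the map taking a section of $H_Y$ on $\bL$ to its classes modulo $\bm_y^{T'}$ and $\bm_{y'}^{T'}$. The target has dimension bounded independently of $y'$. Hence, for some $n\geq1$ bounded independently of $y'$, the spaces $H^0(\oY,n\Xi+H_Y)$ and $H^0(\oY,(n-1)\Xi+H_Y)$ have the same image.

Let $B\subseteq\oY$ be the common zero set of the kernel in $H^0(\oY,n\Xi+H_Y)$. Every section of $nP+H_Y$ is the top coefficient of an element of the kernel, so $B\cap\Xi=\emptyset$. The kernel contains all multiples by the $T'$th power of the maximal ideal of the image $s\in U$ of $y$. So $B$ lies in the fiber $\oY_s$ and is complete. Since $\dim\oY=r-1$, the set $B$ is cut out by $r$ general elements $f_1,\dots,f_r$ of the kernel.

\emph{We claim that $y$ and $y'$ lie in the same connected component of $B$.} Suppose instead that $B=B_1\sqcup B_2$ with $y\in B_1$ and $y'\in B_2$. Let $\cK$ be the Koszul complex of the $f_i$ on $\bL$, twisted so that its term in degree $0$ is $\cO_\bL((r+1)H_Y)$. Its terms have no higher cohomology. So $H^0(\bL,(r+1)H_Y)\to\mathbb H^0(\bL,\cK)$ is surjective.

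The complex $\cK$ is exact off $B$. In the derived category it is therefore a direct sum of complexes supported on $B_1$ and on $B_2$. Decomposing the class of $c_0$ accordingly, we write $c_0=c'+c''$, where $c'$ lies in $(f_1,\dots,f_r)$ near $B_1$, and $c''$ does so near $B_2$. Multiplying by $c_1t^l$ gives
\begin{equation}\label{EqSplit}
c=x'+x'',\qquad x',x''\in S,\qquad o_y(x')\geq T',\qquad o_{y'}(x'')\geq T'.
\end{equation}

For homogeneous $x\in S$, let $g(x)$ be the supremum of $\min_i(o_y(x_i)+o_{y'}(x_i))$ over all finite decompositions $x=\sum x_i$ in $S$. This is a gauge of defect $2a$. By \eqref{EqSplit} we have $g(c)\geq T'$, and so $g(u)\geq T(2a)$. Proposition \ref{PropAmplify}, with $m=1$, gives $g(uS_j)\geq j$ for all $j\geq1$. So every element of $uS_j$ is a sum of functions with $o_y\geq j/2$ or $o_{y'}\geq j/2$.

Apply Lemma \ref{LemCurve}(b) along a chain of complete curves from $y'$ to $y$, together with (F). It follows that $o_y(uS_j)\to\infty$. But $y\notin Z_0$, so $(*)$ and (F) show that $o_y(uS_j)$ is bounded. This proves the claim.

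Since $n$ is bounded, the sets $B$ belong to a bounded family of closed subsets of the projective scheme $\oY_s$. Cutting their components by linear spaces through chosen points, we see that $y$ and $y'$ are joined by a connected curve $\Sigma$ with $\Xi\cdot\Sigma=0$ and degree at most some constant $e$, independent of $y'$.

By properness of Chow varieties, the union of all connected curves $\Sigma\ni y$ in $\oY_s$ of degree at most $e$ with $\Xi\cdot\Sigma=0$ is closed. As $\Xi$ is nef, each component of such a curve is contained in $\Xi$ or disjoint from it. So this union misses $\Xi$, and together with $y$ it is exactly $\Gamma_y$.
\end{proof}

\section{Semiampleness of the positive part}\label{SecSemiample}

\begin{theorem}\label{ThmBig}
The divisor $P$ is semiample. Consequently $R(X;D)$ is finitely generated.
\end{theorem}
\begin{proof}
By (B) and (C), it suffices to show that $P$ is semiample on every reduced closed subscheme $V$ of a closed fiber of $Y\to U$. By noetherian induction, assume this for all proper closed subsets of $V$. Let $V^\nu$ be the normalization of $V$.

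\emph{Step 1: $P$ is semiample on $V^\nu$.} We may assume that $V$ is irreducible and of positive dimension. For a subvariety $V'\subseteq V$, its preimage $\oY_{V'}$ in $\oY$ satisfies
\begin{equation}\label{EqCone}
\Xi^{\dim V'+1}\cdot\oY_{V'}=P^{\dim V'}\cdot V'.
\end{equation}
Let $V^\nu\dashrightarrow Z$ be the nef reduction, with $Z$ projective.

Suppose first that $Z$ is a point, so that $P$ is numerically trivial on $V$. Choose $y\in\bL\setminus Z_0$ above a point $x\in V$. By \eqref{EqCone} and Proposition \ref{PropSeshadri}, every irreducible curve in $V$ through $x$ is dominated by a complete curve in $\bL$ through $y$. Thus the image of $\Gamma_y$ contains $V$. By Proposition \ref{PropBounded}, some complete subvariety of $\bL\setminus Z_0$ is finite and surjective over $V$. The pullback of $P$ to it is trivial. Taking norms shows that $P$ is torsion on $V^\nu$.

Suppose now that $\dim Z>0$, and let $\widehat V\to Z$ be the normalization of the graph. Each closed fiber maps to a proper closed subset of $V$. By induction, (B) and (C), the divisor $P$ is semiample over $Z$. So there is a contraction $h:\widehat V\to V_1$ over $Z$ such that a multiple of $P$ is the pullback of a nef line bundle $P_1$. Moreover $\dim V_1=\dim Z$.

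Choose a very general point $x\in V$, and a subvariety $V'\ni x$ of dimension $\dim Z$ which meets the fiber through $x$ in dimension zero. By (E), there is no $P$-trivial curve in $V'$ through $x$. Hence $\oY_{V'}\cap\bL$ has no complete curve through a point $y\notin Z_0$ above $x$. By Proposition \ref{PropSeshadri} and \eqref{EqCone}, $P$ is big on $V'$. The strict transform of $V'$ dominates $V_1$, so $P_1$ is big.

The exceptional locus $E$ of $P_1$ is therefore a proper closed subset. So $h^{-1}(E)$ maps to a proper closed subset of $V$, and $P$ is semiample on it. By (B), $P_1$ is semiample on $E$, and then on $V_1$. Thus $P$ is semiample on $\widehat V$, and hence on $V^\nu$.

\emph{Step 2: $P$ is semiample on $V$.} Let $\bL_V$ and $\bL^\nu$ be the pullbacks of $\bL$ to $V$ and $V^\nu$. Set $R=\bigoplus_mH^0(V^\nu,mP)$ and $Z=\Spec R$. By Step 1, $R$ is finitely generated and $\bL^\nu\to Z$ is proper with connected fibers. The image $\cR_1\subseteq Z\times Z$ of $\bL^\nu\times_{\bL_V}\bL^\nu$ is closed, and finite over each factor. Let $\cR_n$ be its $n$-fold composite, and let $\cR=\bigcup\cR_n$ be the equivalence relation it generates.

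Each class of closed points under $\cR$ lies in the image of the preimage in $\bL^\nu$ of either $Z_0$ or a single $\Gamma_y$. These preimages are complete and $Z$ is affine, so every class is finite. The constructible sets $\{z\mid\cR_n(z)=\cR_{n+1}(z)\}$ therefore increase and cover $Z(k)$. Since $k$ is uncountable, one of them is all of $Z$. So $\cR$ is a finite equivalence relation.

By (D), $R$ is finite over the subring $R'$ of functions which are constant on the classes. This subring is graded, because $\cR$ is stable under $\mathbb G_m$. Hence the homogeneous elements of $R'$ of positive degree have no common zero on $V^\nu$. Any such element is constant on the fibers of $\bL^\nu\to\bL_V$. It is thus a function on the weak normalization of $\bL_V$, and a $p$-power of it is a function on $\bL_V$. These powers are sections of multiples of $P$ on $V$ without a common zero.
\end{proof}

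\section{Results related to the minimal model program}

We return to an arbitrary perfect field $k$.

\begin{theorem}\label{ThmMain}
Suppose that $(X,\Delta)$ is strongly $F$-regular, or that it is Kawamata log terminal and has a log resolution. Let $M$ be nef and big, let $N_1,\dots,N_r$ be nef, and set $D_i=K_X+\Delta+M+N_i$. Then $R(X;D_1,\dots,D_r)$ is a finitely generated $\Lambda$-algebra.
\end{theorem}
\begin{proof}
In the second case, let $\pi:X'\to X$ be a log resolution. Write $K_{X'}+\Delta'=\pi^*(K_X+\Delta)+E$, with $\Delta'$ and $E$ effective and without common components. Then $(X',\Delta')$ is strongly $F$-regular and $E$ is exceptional. Replacing $D_i$ by $\pi^*D_i+E$ reduces us to the first case.

After extending $k$ and passing to a component, we may assume that $k$ is algebraically closed and uncountable. There is an effective divisor $G$ with $M-\eta G$ ample for all small $\eta>0$. Adding $\eta G$ to $\Delta$, we may assume that every $D_i-(K_X+\Delta)$ is ample. Choose an ample $D_0$ with the same property, and $b>0$ such that all $bD_i$ are Cartier.

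Let $\pi:X'=\mathbb P(\bigoplus_{i=0}^r\cO_X(bD_i))\to X$, with tautological divisor $\xi$. Then $\xi$ is big because $D_0$ is ample, and $\xi/b-\pi^*(K_X+\Delta)$ is ample. Let $E$ be the sum of the coordinate hyperplanes, so that $K_{X'}+E\sim\pi^*K_X$. For $0<\eta<1$, set $\Delta'=\pi^*\Delta+(1-\eta)E$. The pair $(X',\Delta')$ is strongly $F$-regular, being locally the product of $(X,\Delta)$ with a coordinate pair on affine space. For small $\eta$, the divisor $\xi/b-(K_{X'}+\Delta')$ is ample.

By Theorem \ref{ThmBig}, the ring $R(X';\xi)=R(X;bD_0,\dots,bD_r)$ is finitely generated. The ring $R(X;bD_1,\dots,bD_r)$ is a quotient of it.
\end{proof}

\begin{corollary}\label{CorMMP}
Let $(X,\Delta)$ be as in Theorem \ref{ThmMain}.
\begin{itemize}
\item[(a)] If $K_X+\Delta$ is big, then $R(X;K_X+\Delta)$ is finitely generated.
\item[(b)] Every flipping contraction of $(X,\Delta)$ has a flip.
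\item[(c)] If $D$ is nef and $D-(K_X+\Delta)$ is nef and big, then $D$ is semiample.
\end{itemize}
\end{corollary}
\begin{proof}
For (a), reduce to the strongly $F$-regular case as above. Write $K_X+\Delta\sim_\bQ A+E$ with $A$ ample and $E$ effective. Then $(1+\eta)(K_X+\Delta)\sim_\bQ K_X+(\Delta+\eta E)+\eta A$, and Theorem \ref{ThmMain} applies for small $\eta>0$.

For (b), apply (a) over the affine open subsets of the base of the contraction. Every divisor is big for a birational morphism.

For (c), take $H$ ample. The ring $R(X;D,D+H)$ is finitely generated. Suppose that $x$ is a base point of every multiple of $D$. Then every homogeneous generator of positive degree which does not vanish at $x$ has positive degree in $D+H$. So $x$ is a base point of every multiple of $D+\eta H$ for small rational $\eta>0$. This is impossible, since $D+\eta H$ is ample.
\end{proof}

\begin{corollary}\label{CorMinimal}
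Let $X$ be a smooth projective variety of general type over an algebraically closed field of characteristic $p>0$. Then $\bigoplus_mH^0(X,mK_X)$ is finitely generated. Moreover, there is a birational contraction $\varphi:X\dashrightarrow X'$ to a $\bQ$-factorial terminal projective variety with $K_{X'}$ nef.
\end{corollary}
\begin{proof}
The first statement is Corollary \ref{CorMMP}(a). Choose ample divisors $H_1,\dots,H_\rho$ spanning $N^1(X)_\bQ$. Set $G_0=K_X$ and $G_i=K_X+H_i$, and write $G_\alpha=\sum\alpha_iG_i$ for $\alpha\in\bQ_{\geq0}^{\rho+1}$. As in the proof of Corollary \ref{CorMMP}(a), the ring $R(X;G_0,\dots,G_\rho)$ is finitely generated.

The asymptotic order of $G_\alpha$ along a valuation is the value of a linear program in the degrees and orders of the generators. So there is a finite rational fan on whose cones all these orders are linear in $\alpha$. Choose a cone $\mathfrak c$ of full dimension containing $(1,0,\dots,0)$. On a normal projective model $\pi:Y\to X$ we then have
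\[
\pi^*G_\alpha=P_\alpha+N_\alpha\qquad(\alpha\in\mathfrak c),
\]
with both terms linear in $\alpha$, where $P_\alpha$ is semiample and $N_\alpha\geq0$ is the asymptotic fixed part.

Fix a rational $\beta$ in the interior of $\mathfrak c$, and let $\psi:Y\to X'$ be the birational contraction defined by $P_\beta$. Every $P_\alpha$ descends to a nef divisor on $X'$. Let $E$ be a prime divisor which is $\pi$-exceptional or lies in $N_\beta$. Then $H^0(Y,mP_\beta+E)=H^0(Y,mP_\beta)$ for large divisible $m$, so $E$ is $\psi$-exceptional. It follows that $\varphi=\psi\circ\pi^{-1}$ is a birational contraction and that $P_\alpha=\psi^*\varphi_*G_\alpha$. In particular, $K_{X'}$ is $\bQ$-Cartier and nef, and $\pi^*K_X=\psi^*K_{X'}+N$ with $N\geq0$.

Let $B$ be a numerically trivial divisor on $X$. Since $G_\beta$ is a positive multiple of $K_X$ plus an ample divisor, $R(X;G_\beta+B)$ is finitely generated. Asymptotic orders of big divisors are numerical invariants, so $P_\beta+\pi^*B$ is semiample. Hence $\pi^*B$ descends to $X'$. As the $G_\alpha$ span $N^1(X)_\bQ$, we conclude that $X'$ is $\bQ$-factorial and that $\pi^*G-\psi^*\varphi_*G$ depends only on the numerical class of $G$.

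Finally, let $E\subseteq X$ be a prime divisor contracted by $\varphi$. The coefficient of $E$ in $\pi^*G-\psi^*\varphi_*G$ is linear in $G$, is nonnegative on $\mathfrak c$, and equals $1$ for $G=E$. So it is positive for $G=G_\beta$. Adding an ample divisor cannot increase asymptotic orders, so $E$ appears in $N$. Since $X$ is smooth, it follows that $X'$ is terminal.
\end{proof}

\section{Further questions}

For Kawamata log terminal pairs, we used the log resolution only to reach a strongly $F$-regular model.

\begin{question}
Does Theorem \ref{ThmMain} hold for all Kawamata log terminal pairs, without assuming that such a model exists?
\end{question}

In characteristic zero, the canonical bundle formula reduces finite generation of arbitrary canonical rings to the big case. That reduction is not available here.

\begin{question}
Is the canonical ring of every smooth projective variety in characteristic $p$ finitely generated?
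\end{question}

\begin{question}
Suppose that $(X,\Delta)$ is only sharply $F$-pure. Is there a version of Theorem \ref{ThmBig} whose additional hypotheses concern only the centers of $F$-purity?
\end{question}

\end{document}
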